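\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\renewcommand\d{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hf}{\tfrac12}
\begin{document}
\title[Linear independence for $L$-values]{Linear independence for $L$-values\\ of conductors $15$ and $56$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-critical $L$-values of elliptic curves can be written explicitly as periods, but very little is known about their arithmetic nature. We prove that, for an elliptic curve $E$ of conductor $15$, the number $L(E,2)/\pi$ is not a rational linear combination of the imaginary parts of a period and a quasi-period of $E$. In particular, $L(E,2)/(\pi L(E,\chi_{-4},1))$ is irrational, and we show that its irrationality exponent is less than $25$. The same linear independence holds for a curve of conductor $56$ and for an infinite family of Mahler measures.
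\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The only \emph{critical} value of the $L$-function of an elliptic curve $E$ over $\Q$ is $L(E,1)$, and it is a rational multiple of the real period of $E$. If the rule that governs critical values \cite{De79} extended to the next integer, then $L(E,2)$ would be a rational multiple of $\pi\omega$, where $i\omega$ is a purely imaginary period. This is expected never to happen. The expectation is the elliptic counterpart of the conjectured irrationality of $\zeta(3)/\pi^3$.

A first step towards such a question is to have explicit formulas. Rogers and Zudilin \cite{RZ14,Zu13} found a way of converting non-critical $L$-values into integrals of algebraic functions and hypergeometric series, and Moerman \cite{Mo20} obtained period representations of all the values $L(E,k)$, $k\ge2$, for conductor~$32$. Koutschan and Zudilin \cite{KZ21} used the hypergeometric formulas to realize $L(E,2)/(\pi\omega)$ as an Ap\'ery limit for five curves, of conductors $15$, $21$, $24$, $32$ and $56$. Their rational approximations did not lead to an irrationality proof. As far as we know, the irrationality of this quotient has not been established for any elliptic curve. In this paper we establish it for two of the five.

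Throughout, $b$ is a positive integer divisible by $8$ and $z=1/b$. We consider the curve
$$E_b:y^2=x(x+1)(x+b)$$
and the integrals
$$\omega_b=\int_0^1\frac{\d t}{\sqrt{t(1-t)(b-t)}},\qquad
\eta_b=\int_0^1\frac{t\d t}{\sqrt{t(1-t)(b-t)}}.$$
Up to nonzero rational factors, $i\omega_b$ and $i\eta_b$ are the purely imaginary periods of $\mathrm dx/y$ and $x\d x/y$ on $E_b$. The curve $E_{16}$ has conductor $15$, and every curve of this conductor is isogenous to it. The curve $E_8$ has conductor $56$ and corresponds to the newform $q+2q^5-q^7-3q^9-\dotsb$.

Our main result is the following.

\begin{theorem}\label{th1}
For $b=16$ \textup(conductor $15$\textup) and for $b=8$ \textup(conductor $56$\textup), the three numbers
$$\omega_b,\qquad \eta_b,\qquad \frac{L(E_b,2)}{\pi}$$
are linearly independent over $\Q$. In particular, $L(E_b,2)/(\pi\omega_b)$ is irrational.
\end{theorem}

For conductor $15$, the period $\omega_{16}$ is a nonzero rational multiple of the central value $L(E,\chi_{-4},1)$ of the twist by $\chi_{-4}=\bigl(\frac{-4}{\cdot}\bigr)$; see \cite{KZ21}. The last assertion then concerns $L$-values alone, and we prove it in a quantitative form.

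\begin{theorem}\label{th2}
Let $E$ be an elliptic curve of conductor $15$. If $q_1,q_2,q_3$ are integers and $H=\max|q_i|$ is sufficiently large, then
$$\biggl|q_1\omega_{16}+q_2\eta_{16}+q_3\frac{L(E,2)}{\pi}\biggr|>H^{-24}.$$
The number
$$\frac{L(E,2)}{\pi L(E,\chi_{-4},1)}$$
is irrational, and its irrationality exponent is less than $25$.
\end{theorem}

Both theorems follow from Theorem~\ref{general} below, which treats the number
\begin{equation}\label{r}
r_b=\frac{\pi}{\sqrt b}\,G(1/b),\qquad
G(z)={}_3F_2\biggl(\begin{matrix}\frac12,\,\frac12,\,\frac12\\ 1,\,\frac32\end{matrix}\biggm|z\biggr)
=\sum_{k=0}^\infty\frac{(\frac12)_k^2}{k!^2}\,\frac{z^k}{2k+1},
\end{equation}
for every $b$ divisible by $8$. Here $(a)_k=a(a+1)\dotsb(a+k-1)$. The quotient $r_b/\pi$ is the logarithmic Mahler measure of $x+x^{-1}+y+y^{-1}+4/\sqrt b$ (see \cite{KZ21}). We use two known evaluations of these measures:
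\begin{equation}\label{evaluations}
r_{16}=\frac{15}{4\pi}L(E_{16},2),\qquad r_8=\frac{7}{2\pi}L(E_8,2).
\end{equation}
The first was conjectured by Deninger and Boyd and proved by Rogers and Zudilin \cite{RZ14}. The second was conjectured by Rodriguez Villegas and proved by Zudilin \cite[Example~5]{Zu14}.

Pad\'e approximations give the linear independence of contiguous hypergeometric values at points sufficiently close to the origin; see, for instance, \cite{DHK22}. The difficulty here is that \eqref{evaluations} prescribes the points $1/16$ and $1/8$. To reach them we use Hankel determinants of growing size. Such determinants were applied to irrationality questions by Zudilin \cite{Zu17}. Fauzan \cite{Fa26}, in proving the irrationality of $\zeta(5)$, showed that their denominators can be much smaller than an entrywise estimate suggests. Large determinants also underlie the proof for Catalan's constant in \cite{OA26}. Lai \cite{La26} applied Fauzan's method to $1,\zeta(3),\zeta(4)$ by attaching a single linear functional to a hypothetical relation.

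We follow this general strategy. The functional that suits our problem combines sums of one hypergeometric term over the integers and over the half-integers, and the $L$-value enters as a Wronskian of these two sums. Its arithmetic is controlled by recurrences. They show, in particular, that the determinants are divisible by a large power of $2$, and this is where the condition $8\mid b$ is needed.

We write $v_p$ for the $p$-adic valuation, $d_m$ for the least common multiple of $1,\dots,m$ (with $d_0=1$), and $x_+=\max(x,0)$. Unless stated otherwise, implied constants and $o(1)$ terms depend on $b$ only.

\section{A functional attached to a linear form}\label{s2}
Let $\cR$ be the real vector space of rational functions of $k$ whose finite poles are simple and lie at negative integers. The operator
$$\nabla R(k)=k^2R(k)-z(k+\hf)^2R(k+1)$$
maps $\cR+\mathbb Rk^{-1}$ to $\cR$. The polynomial $\nabla k^m$ has leading term $(1-z)k^{m+2}$, and
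\begin{equation}\label{pole}
\nabla\frac1{k+s}=\frac{s^2}{k+s}-\frac{z(s+\frac12)^2}{k+s+1}+(1-z)(k-s).
\end{equation}
Hence $1$, $k$, the polynomials $\nabla k^m$ for $m\ge0$ and the functions $\nabla(k+j)^{-1}$ for $j\ge0$ form a basis of $\cR$. Every real triple $(m_0,m_1,c)$ therefore determines a unique linear functional $\cL$ on $\cR$ such that
\begin{equation}\label{def}
\cL(1)=m_0,\qquad \cL(k)=m_1,\qquad
\cL(\nabla R)=cR(\hf)\quad\text{for }R\in\cR+\mathbb Rk^{-1}.
\end{equation}
If the triple is rational, then $\cL$ takes rational values on $\cR\cap\Q(k)$.

To express $\cL$ by convergent series, put
$$g(k)=\frac{\Gamma(k+\frac12)}{\sqrt\pi\,\Gamma(k+1)}=\frac2\pi\int_0^{\pi/2}\sin^{2k}\vartheta\d\vartheta,
\qquad w(k)=g(k)^2z^k,$$
the integral being valid for $\operatorname{Re}k>-\frac12$. For $R\in\cR$ define
\begin{gather*}
\sigma_0(R)=\sum_{k=0,1,2,\dots}R(k)w(k),\qquad
\sigma_1(R)=\pi^2z^{-1/2}\sum_{k=\frac12,\frac32,\dots}R(k)w(k),\\
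\sigma_2(R)=\sum_{k\in\Z}(Rw)'(k).
\end{gather*}
The function $w$ has double zeros at the negative integers. Thus all terms of the last sum are defined, and a negative $k$ contributes only if it is a pole of $R$.

\begin{lemma}\label{decomposition}
We have $\cL=\alpha\sigma_0+c\sigma_1+\varepsilon\sigma_2$, where $\alpha$ and $\varepsilon$ are linear forms in $m_0,m_1,c$ with coefficients depending on $b$ only, and
\begin{equation}\label{eps}
2\pi\sqrt b\,\varepsilon=\bigl(2(b-1)m_1-m_0\bigr)\omega_b+m_0\eta_b-4bc\,r_b.
\end{equation}
\end{lemma}

\begin{proof}
Since $(k+1)^2w(k+1)=z(k+\frac12)^2w(k)$, we have
$$w(k)\nabla R(k)=k^2R(k)w(k)-(k+1)^2R(k+1)w(k+1).$$
So the three sums telescope. Using $g(\frac12)=2/\pi$, we find
$$\sigma_0(\nabla R)=\sigma_2(\nabla R)=0,\qquad\sigma_1(\nabla R)=R(\hf).$$

Regard $z\in(0,1)$ as a variable for a moment, and write $\theta=z\frac{\mathrm d}{\mathrm dz}$,
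$$F=\sigma_0(1),\qquad \widetilde F=z^{1/2}\sigma_1(1),\qquad F^*=\sigma_2(1).$$
Then $\sigma_0,\sigma_1,\sigma_2$ are the functionals \eqref{def} for the triples
\begin{equation}\label{triples}
(F,\theta F,0),\qquad (z^{-1/2}\widetilde F,z^{-1/2}\theta\widetilde F,1),\qquad (F^*,\theta F^*,0).
\end{equation}
The choice $R=1$ shows that the operator
$$\mathcal D=\theta^2-z(\theta+\hf)^2=\theta(1-z)\theta-\tfrac z4$$
annihilates $F$ and $F^*$, while $\mathcal D\widetilde F=z^{1/2}$. The Wronskian $W(f)=(1-z)(F\,\theta f-f\,\theta F)$ satisfies $\theta W(f)=F\,\mathcal Df$. Since $F^*-F\log z$ and $z^{-1/2}\widetilde F$ are power series, integration from $z=0$ gives
$$W(F^*)=1,\qquad W(\widetilde F)=2z^{1/2}G(z).$$
Consequently the linear form
$$\varepsilon=(1-z)(m_1F-m_0\,\theta F)-2cG$$
takes the values $0,0,1$ on the triples \eqref{triples}. These triples thus form a basis of $\mathbb R^3$, and the decomposition follows.

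Finally, \eqref{pole} with $s=0$ gives
\begin{equation}\label{first}
\cL\biggl(\frac{k+\frac12}{k+1}\biggr)=m_0-2(b-1)m_1+4bc.
\end{equation}
Expanding $(1-zt)^{-1/2}$ under the integral sign and applying \eqref{first} to $\sigma_0$, we get
$$\omega_b=\frac{\pi}{\sqrt b}F,\qquad
\eta_b=\frac{\pi}{\sqrt b}\,\sigma_0\biggl(\frac{k+\frac12}{k+1}\biggr)=\frac{\pi}{\sqrt b}\bigl(F-2(b-1)\theta F\bigr).$$
Together with \eqref{r}, this proves \eqref{eps}.
\end{proof}

A relation between $\omega_b$, $\eta_b$ and $r_b$ would therefore make a nonzero combination of $\sigma_0$ and $\sigma_1$ rational on all of $\cR\cap\Q(k)$. From now on, $(m_0,m_1,c)$ is a nonzero triple of \emph{integers}.

\section{Hankel determinants and their non-vanishing}\label{s3}
Fix $n\ge4$ and put $\Pi(k)=(k+1)_n$. The next lemma is a difference analogue of the Wronskian argument that is customary for Pad\'e approximations.

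\begin{lemma}\label{zero}
If $Q$ is a nonzero real polynomial of degree $q$, then $\cL(k^mQ/\Pi)\ne0$ for some $m$ with $0\le m\le q+3$.
\end{lemma}

\begin{proof}
Expand $(k+s)^{-1}=\sum_{m\ge0}(-k)^ms^{-m-1}$ and apply $\cL$ termwise to define the formal series
$$T(s)=\cL\biggl(\frac1{k+s}\biggr),\qquad S(s)=\cL\biggl(\frac{Q(k)}{(k+s)\Pi(k)}\biggr).$$
By \eqref{pole} and \eqref{def},
\begin{equation}\label{difference}
s^2T(s)-z(s+\hf)^2T(s+1)=\gamma(s),\qquad
\gamma(s)=\frac c{s+\frac12}+(1-z)(m_0s-m_1).
\end{equation}
Likewise, the numbers $T_j=\cL(1/(k+j))$ for $j\ge1$, together with $T_0=0$, satisfy
\begin{equation}\label{Tj}
j^2T_j-z(j+\hf)^2T_{j+1}=\gamma(j)\qquad(j\ge0).
\end{equation}
The expression
$$P(s)=\cL\biggl(\frac{Q(-s)\Pi(k)-Q(k)\Pi(-s)}{(k+s)\Pi(k)}\biggr)$$
is a polynomial in $s$, because the numerator is divisible by $k+s$. It satisfies
$$P(s)=Q(-s)T(s)-\Pi(-s)S(s),\qquad P(j)=Q(-j)T_j\quad(1\le j\le n).$$

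Suppose that the assertion fails, so that $S(s)=O(s^{-q-5})$ as a formal series. Then $U(s)=P(s)/Q(-s)$ satisfies $U-T=O(s^{n-2q-5})$. By \eqref{difference}, the polynomial
$$(s+\hf)Q(-s)Q(-s-1)\bigl(s^2U(s)-z(s+\hf)^2U(s+1)-\gamma(s)\bigr)$$
has degree at most $n-2$. By \eqref{Tj} it vanishes at $s=1,\dots,n-1$. It is therefore zero, and $U$ is a rational solution of \eqref{difference}.

Assume that $U$ has a pole, and let $s_0$ and $s_1$ be its leftmost and rightmost poles in the corresponding class modulo $\Z$. At $s=s_0-1$ the function $U(s+1)$ has a pole and $U(s)$ does not, which forces $s_0-1=-\frac12$. Thus $s_1\ge\frac12$. But then $s^2U(s)$ is the only term of the equation with a pole at $s_1$, which is impossible.

So $U$ is a polynomial, and hence $c=0$. If $U\ne0$, the left-hand side of the equation has degree at least $2$, whereas $\deg\gamma\le1$. Therefore $U=0$ and $\gamma=0$, contrary to $(m_0,m_1,c)\ne0$.
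\end{proof}

\begin{lemma}\label{nonzero}
There is an $h$ with $n-3\le h\le n$ such that the bilinear form $\cL(PQ/\Pi)$ is nondegenerate on the polynomials of degree less than $h$.
\end{lemma}

\begin{proof}
Let $h\le n$ be maximal with the nondegeneracy property, allowing $h=0$. There is a monic polynomial $Q$ of degree $h$ orthogonal to all polynomials of smaller degree. Let $m$ be minimal with $\cL(k^mQ/\Pi)\ne0$. Then $h\le m\le h+3$ by Lemma~\ref{zero}.

In the basis $1,\dots,k^{h-1},Q,kQ,\dots,k^{m-h}Q$ of the polynomials of degree at most $m$, the form is block diagonal. The first block is nondegenerate. The entry $\cL(k^{i+j}Q^2/\Pi)$ of the second block vanishes for $i+j<m-h$ and is nonzero for $i+j=m-h$, so that block is nondegenerate too. Maximality gives $m+1>n$, whence $h\ge n-3$.
\end{proof}

Fix such an $h$ and set $\ell=n-h+1$, so that $1\le\ell\le4$. We will work with the functions
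$$\rho_i(k)=\frac{(k+\frac12)_i}{(k+1)_i},\qquad
\phi_i(k)=\frac{(\frac12)_i}{(k+1)_i},\qquad
\tau_j(k)=\frac{(k+\frac12)_j}{(\frac12)_j}.$$
Euler's beta integral gives
\begin{equation}\label{beta}
g(k)\rho_i(k)=\frac2\pi\int_0^{\pi/2}\sin^{2k+2i}\vartheta\d\vartheta,\qquad
g(k)\phi_i(k)=\frac2\pi\int_0^{\pi/2}\sin^{2k}\vartheta\cos^{2i}\vartheta\d\vartheta.
\end{equation}
In particular, the linear map $y^i\mapsto\rho_i$ sends $(1-y)^i$ to $\phi_i$. Both $(\Pi\phi_{\ell+i})_{0\le i<h}$ and $(\tau_j)_{0\le j<h}$ are bases of the polynomials of degree less than $h$. Hence
$$\Delta_n=\det\bigl(\cL(\phi_{\ell+i}\tau_j)\bigr)_{0\le i,j<h}$$
is a nonzero rational number.

\section{The determinants at the finite primes}\label{s4}
In this section we bound $|\Delta_n|$ from below by estimating all its valuations. Put
$$a_{i,j}=\cL(\rho_i\tau_j),\qquad
A_{i,j}=\cL(\phi_i\tau_j)=\sum_{m=0}^i(-1)^m\binom ima_{m,j},$$
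and
$$u_m=\rho_m(\hf)=\frac{m!}{(\frac32)_m}=\int_0^1(1-t^2)^m\d t.$$
We have $d_{2m+1}u_m\in\Z$ and $v_2(u_m)=m+v_2(m!)$. In particular,
\begin{equation}\label{u2}
\max\bigl(\lfloor 3m/2\rfloor,\;2m-\log_2(m+1)\bigr)\le v_2(u_m)\le2m.
\end{equation}

\begin{lemma}\label{recurrences}
For $i,j\ge0$ we have
\begin{align}
a_{i+1,j+1}&=b\,(a_{i,j+1}-a_{i,j}-4cu_iu_j),\label{rec-a}\\
A_{i+1,j+1}&=bA_{i,j}-(b-1)A_{i,j+1}+\frac{4bc\,u_j}{2i+1}.\label{rec-A}
\end{align}
Each of the sequences $x_m=a_{m,0}$ and $x_m=a_{0,m}$ has $x_0,x_1\in\Z$ and satisfies
\begin{equation}\label{rec-x}
(2m-1)x_m=2(1+\beta)(m-1)x_{m-1}-\beta(2m-3)x_{m-2}+\beta e_m\qquad(m\ge2).
\end{equation}
Here $\beta=b$ and $e_m=4c(u_{m-1}-u_{m-2})$ for the first sequence, while $\beta=b/(b-1)$ and $e_m=4cu_{m-2}$ for the second.
\end{lemma}

\begin{proof}
From the definitions,
\begin{gather*}
(k+\hf)\rho_i(k+1)=(k+1)\rho_{i+1}(k),\qquad
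(k+\hf)\tau_j(k+1)=(j+\hf)\tau_{j+1}(k),\\
k\tau_j=(j+\hf)(\tau_{j+1}-\tau_j).
\end{gather*}
These relations give
\begin{align*}
\nabla\frac{\rho_i\tau_j}{(j+\frac12)k}&=\rho_i\tau_{j+1}-\rho_i\tau_j-z\rho_{i+1}\tau_{j+1},\\
\nabla\frac{-\rho_i}{2k(k+i+1)}&=-\frac{k\rho_i}{2(k+i+1)}+z\frac{(k+\frac12)\rho_{i+1}}{2(k+i+2)}\\
&=(i+\hf)\rho_i-(1+z)(i+1)\rho_{i+1}+z(i+\tfrac32)\rho_{i+2},\\
\nabla\frac{\tau_j}{j+\frac12}&=(j+\hf)\tau_j-(2-z)(j+1)\tau_{j+1}+(1-z)(j+\tfrac32)\tau_{j+2}.
\end{align*}
The three functions under $\nabla$ belong to $\cR+\mathbb Rk^{-1}$. Their values at $k=\frac12$ are $4u_iu_j$, $2(u_{i+1}-u_i)$ and $2u_j$, respectively. Applying $\cL$ proves \eqref{rec-a} and both cases of \eqref{rec-x}.

Formula \eqref{rec-A} follows from \eqref{rec-a} by taking alternating binomial sums in the first index, since $\sum_m(-1)^m\binom imu_m=1/(2i+1)$. The initial values are $a_{0,0}=m_0$, $a_{0,1}=m_0+2m_1$ and the value $a_{1,0}$ given in \eqref{first}.
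\end{proof}

Set
$$\lambda=\begin{cases}2&\text{if }16\mid b,\\ \frac32&\text{otherwise},\end{cases}$$
so that $v_2(\beta)=v_2(b)\ge2\lambda$.

\begin{lemma}\label{boundary}
For both sequences in Lemma~\textup{\ref{recurrences}},
$$d_{2m}^2x_m\in\sum_{l=0}^m\Z[\hf]\,\beta^l\qquad\text{and}\qquad
v_2(x_m)\ge\lambda m-O(\log(m+2)).$$
\end{lemma}

\begin{proof}
Let
$$X(t)=\sum_{m\ge0}x_mt^m,\qquad N(t)=-x_0+x_1t+\beta\sum_{m\ge2}e_mt^m,\qquad D(t)=(1-t)(1-\beta t).$$
With $\theta_t=t\frac{\mathrm d}{\mathrm dt}$, the recurrence \eqref{rec-x} reads
\begin{equation}\label{ode}
\sqrt D\,(2\theta_t-1)\bigl(\sqrt D\,X\bigr)=N.
\end{equation}

\medskip\noindent
(a) \textsl{Odd primes}.
By \eqref{ode} we have $X=D^{-1/2}(2\theta_t-1)^{-1}(D^{-1/2}N)$. The coefficient of $t^l$ in $D^{-1/2}$ is a polynomial in $\beta$ of degree at most $l$ over $\Z[\frac12]$. Up to the order $t^m$, one factor $d_{2m}$ clears the denominators of the $e_l$, and a second one clears the divisions by $2l-1$. This proves the first assertion.

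\medskip\noindent
(b) \textsl{The prime $2$ when $\lambda=\frac32$}.
We claim that $v_2(x_m)\ge\lceil3m/2\rceil-2$. This is true for $m=0,1$. From $m-1$ to $m$ the bound increases by $1$ if $m$ is even and by $2$ if $m$ is odd, hence by at most $v_2(2(m-1))$. From $m-2$ to $m$ it increases by $3=v_2(\beta)$. The term $\beta e_m$ satisfies the bound by \eqref{u2}. The claim now follows from \eqref{rec-x} by induction.

\medskip\noindent
(c) \textsl{The prime $2$ when $\lambda=2$}.
Here the coefficient of $t^l$ in $(1-\beta t)^{\pm1/2}$ has valuation at least $2l$. Write
$$(1-\beta t)^{1/2}X=\sum_{m\ge0}\tilde x_mt^m,\qquad (1-\beta t)^{-1/2}N=\sum_{m\ge0}\tilde n_mt^m.$$
Then $v_2(\tilde n_m)\ge2m-O(\log(m+2))$ by \eqref{u2}. Equation \eqref{ode} becomes
$$(2m-1)\tilde x_m-2(m-1)\tilde x_{m-1}=\tilde n_m,$$
whose solution is
$$\tilde x_m=u_{m-1}\sum_{l=1}^m\frac{\tilde n_l}{(2l-1)u_{l-1}}\qquad(m\ge1).$$
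By \eqref{u2} again, $v_2(\tilde x_m)\ge2m-O(\log(m+2))$. Multiplication by $(1-\beta t)^{-1/2}$ preserves this estimate.
\end{proof}

\begin{lemma}\label{entries}
Let $0\le i,j\le n$. Then
\begin{enumerate}
\item[(i)] $v_2(a_{i,j})\ge\lambda(i+j)-O(\log n)$;
\item[(ii)] $d_{2n}^2(b-1)^{(j-i)_+}A_{i,j}\in\Z[\frac12]$;
\item[(iii)] $v_p(A_{i,j})\ge-v_p\bigl((\frac12)_j\bigr)$ for every prime $p>\max(b,2i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{boundary} gives (i) and (ii) when $i=0$ or $j=0$. The general case of (i) follows by induction on $i$ from \eqref{rec-a}, \eqref{u2} and $v_2(b)\ge2\lambda$, with no increase in the error term. The general case of (ii) follows in the same way from \eqref{rec-A}, where the factor $b-1$ compensates for the shift from $j$ to $j+1$.

For (iii), note that $2$, $z$ and $1-z$ are $p$-adic units. The relations $\cL(\nabla k^m)=2^{-m}c$ show inductively that all $\cL(k^m)$ are $p$-integral. By \eqref{Tj}, so are $T_1,\dots,T_i$, because $2i-1<p$. The partial fraction decomposition of $(k+\frac12)_j/(k+1)_i$ has $p$-integral coefficients, since the poles are distinct modulo $p$. Hence $(\frac12)_jA_{i,j}$ is $p$-integral.
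\end{proof}

\begin{lemma}\label{lower}
As $n\to\infty$, uniformly in the nonzero integer triple $(m_0,m_1,c)$,
$$\log|\Delta_n|\ge\Bigl(\lambda\log2-\tfrac14\log(b-1)-\tfrac{31}{12}-o(1)\Bigr)n^2.$$
\end{lemma}

\begin{proof}
We use $\log|\Delta_n|=\sum_pv_p(\Delta_n)\log p$ and assume that $\sqrt{2n}>b$.

\medskip\noindent
(a) \textsl{The prime $2$}.
The polynomials $(1-y)^{\ell+i}$ and the polynomials $(1-y)^\ell y^i$, for $0\le i<h$, span the same lattice. After unimodular row operations, the $(i,j)$ entry of our matrix is therefore an integer combination of $a_{i,j},\dots,a_{i+\ell,j}$. Lemma~\ref{entries}(i) gives
$$v_2(\Delta_n)\ge\lambda h(h-1)-O(n\log n).$$

\medskip\noindent
(b) \textsl{Odd primes $p\le\sqrt{2n}$}.
Let $i\mapsto j(i)$ be a permutation of $\{0,\dots,h-1\}$. If exactly $l$ indices satisfy $j(i)>i$, then
$$\sum_i(j(i)-i)_+\le l(h-l)\le h^2/4.$$
By Lemma~\ref{entries}(ii),
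$$v_p(\Delta_n)\ge-2h\,v_p(d_{2n})-\tfrac14h^2v_p(b-1).$$
These primes together contribute at least $-\frac14n^2\log(b-1)-O(n^{3/2}\log n)$.

\medskip\noindent
(c) \textsl{Primes $p>\sqrt{2n}$}.
By Lemma~\ref{entries}(ii), every $A_{i,j}$ has valuation at least $-2$, and is $p$-integral if $p>2n$. If $i<p/2$, then part (iii) of that lemma improves the bound to $0$ for $j<p/2$ and to $-1$ for $j<3p/2$.

Consider one term in the expansion of $\Delta_n$. It is a product of numbers $A_{i,j}$ with distinct indices $i\in[1,n]$ and distinct indices $j\in[0,n-1]$. At most $(n-p/2)_++1$ factors have $i>p/2$, and each of them loses at most $2$. At most $p/2$ factors have $i<p/2$. Such a factor loses at most one unit for $j>p/2$ and one further unit for $j>3p/2$. Thus $v_p(\Delta_n)\ge-nf(p/n)-2$, where
$$f(x)=2\Bigl(1-\frac x2\Bigr)_++\min\Bigl(\frac x2,\Bigl(1-\frac x2\Bigr)_+\Bigr)
+\min\Bigl(\frac x2,\Bigl(1-\frac{3x}2\Bigr)_+\Bigr).$$
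We have
$$\int_0^2f(x)\d x=2+\frac12+\frac1{12}=\frac{31}{12}.$$
By the prime number theorem, the primes $\sqrt{2n}<p\le2n$ contribute at least $-(\frac{31}{12}+o(1))n^2$. Adding the three contributions finishes the proof.
\end{proof}

\section{From determinants to linear independence}\label{s5}
To bound $|\Delta_n|$ from above, we compare $\cL$ with the positive functional
$$\sigma(R)=\sum_{k=0,\frac12,1,\frac32,\dots}R(k)g(k)z^k.$$
It defines an inner product $\sigma(PQ/\Pi)$ on real polynomials, with norm $\|P\|=\sigma(P^2/\Pi)^{1/2}$.

\begin{lemma}\label{gram}
The determinant $\Delta_n^*=\det\bigl(\sigma(\phi_{\ell+i}\tau_j)\bigr)_{0\le i,j<h}$ satisfies
$$\log|\Delta_n^*|\le-\tfrac12n^2\log\bigl(32(\sqrt b-1)\bigr)+O(n\log n).$$
\end{lemma}

\begin{proof}
Column operations allow us to replace $\tau_j$ by the polynomial
$$\frac{j!}{2^j(\frac12)_j}\binom{2k}j,$$
which has the same leading term. Note that $j!/(\frac12)_j=(2j+1)u_j\le2j+1$. Put $\xi=\sin\vartheta/\sqrt b$. From \eqref{beta} and $\sum_l\binom lj\xi^l=\xi^j/(1-\xi)^{j+1}$ we obtain
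$$\sigma\biggl(\phi_{\ell+i}\binom{2k}j\biggr)
=\frac2\pi\int_0^{\pi/2}(\cos^2\vartheta)^i\Bigl(\frac{\xi}{1-\xi}\Bigr)^j\,\frac{\cos^{2\ell}\vartheta}{1-\xi}\d\vartheta.$$
Here $\cos^2\vartheta$ ranges over $[0,1]$, and $\xi/(1-\xi)$ ranges over $[0,1/(\sqrt b-1)]$.

By further row and column operations, replace the powers of these two quantities by the monic Chebyshev polynomials of the respective intervals. On an interval of length $L$, the polynomial of degree $i$ is bounded by $2(L/4)^i$. The resulting $(i,j)$ entry, including its column factor, is
$$O\Bigl(n\cdot4^{-i}\bigl(8(\sqrt b-1)\bigr)^{-j}\Bigr).$$
Expanding the determinant and using $h=n+O(1)$ proves the lemma.
\end{proof}

\begin{lemma}\label{norms}
Let $\Lambda_b=32(b+1)(1+\sqrt{2b})^2$. If $P$ and $Q$ have degree less than $n$ and $\|P\|=\|Q\|=1$, then
$$|\sigma_0(PQ/\Pi)|\le1,\qquad|\sigma_1(PQ/\Pi)|\le\pi^2\sqrt b,\qquad
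|\sigma_2(PQ/\Pi)|\le n^{O(1)}\Lambda_b^n.$$
\end{lemma}

\begin{proof}
The first two bounds follow from the Cauchy--Schwarz inequality, because $0<g(k)\le1$ for $k\ge0$.

For an integer $m$ with $0\le m\le n$ we have $g(m)\ge1/(2n+1)$ and $\Pi(m)\le2^{m+n}n!$. Therefore
$$P(m)^2\le(2n+1)\,2^nn!\,(2b)^m,$$
and the same holds for $Q$. Put $M=2(1+\sqrt{2b})^2$. Lagrange interpolation at $0,1,\dots,n$ shows that
\begin{equation}\label{lagrange}
|P(s)Q(s)|\le n^{O(1)}M^nn!\,\biggl|\binom s{n+1}\biggr|^2
\end{equation}
for every complex $s$ at distance at least $\frac14$ from these nodes.

The term of $\sigma_2(PQ/\Pi)$ with $k=-j$, where $1\le j\le n$, has absolute value
$$\frac{|P(-j)Q(-j)|}{(j-1)!\,(n-j)!}\cdot\frac{(j-1)!^2}{(\frac12)_j^2}\,b^j.$$
We have $(j-1)!/(\frac12)_j\le2$ and $\bigl|\binom{-j}{n+1}\bigr|\le4^n$. By \eqref{lagrange}, these terms add up to at most
$$n^{O(1)}(16M)^n\sum_j\binom njb^j\le n^{O(1)}\Lambda_b^n.$$

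For $k\ge0$ we apply Cauchy's estimate on the circle $|s-k|=\frac14$. There $g(s)=O(1)$, $|\Pi(s)|\ge\frac34(n-1)!$ and $\bigl|\binom s{n+1}\bigr|\le2^{k+n+1}$. So these terms add up to at most
$$n^{O(1)}(4M)^n\sum_{k\ge0}(4/b)^k\le n^{O(1)}\Lambda_b^n.\qedhere$$
\end{proof}

The lower and upper bounds are compared through the constant
$$\delta_b=\Bigl(\lambda+\frac52\Bigr)\log2-\frac{31}{12}-\frac14\log\frac{\sqrt b+1}{\sqrt b-1}.$$
It is positive for every $b$ divisible by $8$. Indeed, $(\sqrt b+1)/(\sqrt b-1)\le(9+4\sqrt2)/7<2.1$, so that
$$\delta_b>4\log2-\tfrac{31}{12}-\tfrac14\log2.1>2.7725-2.5834-0.1855>0.$$

\begin{theorem}\label{general}
Let $b$ be a positive multiple of $8$, and let $\mu>(\log\Lambda_b)/\delta_b$. There is a constant $C=C(b,\mu)>0$ such that
$$|q_1\omega_b+q_2\eta_b+q_3r_b|\ge CH^{1-\mu},\qquad H=\max|q_i|,$$
for all integers $q_1,q_2,q_3$, not all zero. In particular, $\omega_b$, $\eta_b$ and $r_b$ are linearly independent over $\Q$.
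\end{theorem}

\begin{proof}
Take the functional $\cL$ attached to the nonzero integer triple
$$m_0=4b(b-1)q_2,\qquad m_1=2b(q_1+q_2),\qquad c=-(b-1)q_3.$$
In Lemma~\ref{decomposition} we then have $\alpha=O(H)$, $c=O(H)$ and
$$2\pi\sqrt b\,\varepsilon=4b(b-1)(q_1\omega_b+q_2\eta_b+q_3r_b).$$
By Lemma~\ref{norms}, the bilinear form $\cL(PQ/\Pi)$ on the polynomials of degree less than $h$ has norm at most
$$K_n=C_0H+|\varepsilon|\,n^{O(1)}\Lambda_b^n,$$
where $C_0\ge1$ depends on $b$ only. Its determinant in an orthonormal basis equals $\Delta_n/\Delta_n^*$. Lemmas~\ref{lower} and~\ref{gram} therefore give
$$K_n^h\ge|\Delta_n/\Delta_n^*|\ge e^{(\delta_b-o(1))n^2}.$$

Choose $0<\delta<\delta_b$ and $\Lambda>\Lambda_b$ with $(\log\Lambda)/\delta\le\mu$. There is an $n_0$, independent of $q_1,q_2,q_3$, such that
$$C_0H+|\varepsilon|\Lambda^n\ge e^{\delta n}\qquad\text{for all }n\ge n_0.$$
Take the least $n\ge n_0$ with $e^{\delta n}\ge2C_0H$. Then $|\varepsilon|\ge C_0H\Lambda^{-n}$, while $\Lambda^n\le\Lambda^{n_0+1}(2C_0H)^\mu$. This is the required estimate.
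\end{proof}

\begin{proof}[Proof of Theorems~\textup{\ref{th1}} and~\textup{\ref{th2}}]
Theorem~\ref{th1} follows from Theorem~\ref{general} and the evaluations \eqref{evaluations}. For $b=16$ we have
$$\delta_{16}=\tfrac92\log2-\tfrac{31}{12}-\tfrac14\log\tfrac53>0.408,\qquad
\log\Lambda_{16}=\log\bigl(544(1+4\sqrt2)^2\bigr)<10.1.$$
We may thus take $\mu=24.8$, which gives the inequality in Theorem~\ref{th2} for large $H$. The case $q_2=0$ shows that $L(E,2)/(\pi\omega_{16})$ has irrationality exponent at most $24.8$. The same is then true of its nonzero rational multiple $L(E,2)/(\pi L(E,\chi_{-4},1))$.
\end{proof}

\begin{remark}
The series \eqref{r} also represents $L(E,2)$ for conductor $24$, with $b=4$, and for conductor $32$, with $b=2$. In these cases \eqref{rec-a} supplies too small a power of $2$ for the estimates above to succeed, so the corresponding quotients are not covered. Nor does the argument decide whether $L(E,2)$ itself, or the Mahler measure $L'(E,0)=r_{16}/\pi$, is irrational for conductor $15$. The latter would follow if $\pi$ could be added to the three numbers in Theorem~\ref{th1}.
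\end{remark}

\end{document}
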